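\documentclass{elsart}
\usepackage{amssymb}

\def\reff#1{(\ref{#1})}
\def\vep{{\varepsilon}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\K{{\mathcal K}}
\def\be{{\beta}}
\def\de{{\delta}}
\def\la{{\lambda}}
\def\ka{{\kappa}}
\def\th{{\theta}}
\def\vol{{\rm vol}\,}
\def\hnu{{\widehat\nu}}

\begin{document}

\begin{frontmatter}
\title{Microscopic facets for large contours\\
in Ising models beyond the perturbative regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ising model on a torus of side $L$ in dimension
$d\ge3$, with the magnetization fixed so that a droplet of one phase
forms inside the other. Let $\be$ be any inverse temperature above the
critical one of dimension $d-1$. We show that the droplet has facets
that are flat on the scale of the lattice. At each of its $2d$ faces
the cross-section drops from order $L^{d-1}$ to an arbitrarily small
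fraction of it within a bounded number of layers, and a single lattice
plane carries a positive fraction of the surface of the droplet. The
exceptional probability is at most $\exp(-L^{d-2})$. The proof uses no
low-temperature expansion. Reflection positivity bounds the cost of
changing the volume of the droplet, an exchange of clusters moves its
cap onto an independent Dobrushin interface, and a many-layer version
of van Beijeren's inequality bounds the probability of finding the cap
there.
\end{abstract}

\end{frontmatter}

\section{Introduction}

At low temperature the ``$+$'' phase of the Ising model contains only
rare islands of $-$ spins, bounded by Peierls contours. Ferrari and
Picco \cite{fp} made this rarity precise by showing that the long
contours are close to a Poisson process. The next question is what a
very large island looks like. One can be produced by fixing the number
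of $-$ spins. After rescaling it converges to the Wulff crystal, which
in dimension $d\ge3$ has flat facets at low enough temperature. This
convergence does not say whether the random island has facets: its top
could be a hill with a diverging number of terraces. Bodineau,
Schonmann and Shlosman \cite{bss} conjectured that it does have them.
They proved the analogous statement for the solid-on-solid model at
very low temperature, in the form of a jump in the area of the
successive layers, and conjectured that this jump persists up to the
roughening temperature.

We prove the jump for the Ising model itself, in every dimension
$d\ge3$ and at every temperature below the critical temperature of
dimension $d-1$. This is the whole range in which the classical
results give a rigid interface \cite{vb} and macroscopic facets
\cite{bfl,bef}. Section 2 contains the definitions, the theorem and a
discussion of earlier work. In Section 3 we describe the graphical
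representations and the coarse graining. The theorem is proved in
Section 4.

\section{Definitions and the main result}

Let $d\ge3$, $D=d-1$ and $\T=(\Z/L\Z)^d$ with $L$ even. A configuration
is identified with its set $\eta\subset\T$ of $-$ spins. Its contours
consist of the plaquettes separating $\eta$ from its complement, and
$|\partial\eta|$ is the number of these plaquettes. The Gibbs measure
and the canonical measure are
\[
 \mu(\eta)={\e^{-\be|\partial\eta|}\over Z}\,,\qquad
 \mu_n=\mu(\,\cdot\mid|\eta|=n).
\]
Let $\be_c(k)$ be the critical inverse temperature of $\Z^k$ in this
normalization; thus $\be_c(2)=\log(1+\sqrt2)$. For $\be>\be_c(d)$ let
$\nu^+$ and $\nu^-$ be the pure phases, $m^*$ the spontaneous
magnetization, and $\rho_\pm=(1\mp m^*)/2$ the density of $\eta$ under
$\nu^\pm$. If the $-$ phase fills a fraction $v$ of the torus, the
number of $-$ spins is about $n_v:=(\rho_++m^*v)L^d$. A \emph{layer} is
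the set of sites with a given value of one coordinate. The fraction of
a layer $H$ occupied by the $-$ phase is measured by
\[
 a(H):={1\over m^*}\Bigl({|\eta\cap H|\over L^D}-\rho_+\Bigr).
\]

We recall the Wulff construction. Let $W_v$ be the Wulff shape of
volume $v$. It is a convex body, symmetric under the coordinate
reflections, with surface energy $f(v)=w\,v^{D/d}$ for some $w>0$. Let
$v_0\in(0,1/2)$ be such that for $v<v_0$ the width $\ell_v$ of $W_v$
along the axes is less than 1, and the translates of $W_v$ are the only
minimizers of the surface energy at volume $v$ in the unit torus. Say
that $\eta$ is \emph{$\th$-close} to a translate $W$ of $W_v$ if, for
every set $I$ of consecutive layers, $L^{-1}\sum_{H\in I}a(H)$ differs
by at most $\th$ from the volume of $W$ in the corresponding slab. For
$0<v<v_0$,
\begin{equation}
 \label{w1}
 \log\mu(n_v\le|\eta|\le L^d/2)=-(f(v)+o(1))L^D,
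\end{equation}
and for each $\th>0$ there is $c>0$ such that, for large $L$,
\begin{equation}
 \label{w2}
 \mu\Bigl(\bigl||\eta|-n_v\bigr|\le cL^d,\ \eta\hbox{ is $\th$-close to no
 translate of }W_v\Bigr)\le\e^{-(f(v)+c)L^D}.
\end{equation}
These are the surface order large deviation bounds of \cite{bo,cp}; for
the torus see \cite{biv}, where \reff{w2} is the upper bound combined
with exponential tightness. They hold for all $\be>\be_c(d)$ by
\cite{slab,bo2}.

\begin{thm}
\label{main}
Fix $d\ge3$, $\be>\be_c(d-1)$, $0<v<v_0$ and $n=n_v+o(L^d)$. There is
$a_0>0$ such that for every $\vep>0$ there is $K<\infty$ with the
following property. For all large $L$, with $\mu_n$-probability at
least $1-\exp(-L^{d-2})$, the configuration is $\vep$-close to a
translate $W$ of $W_v$, and in each coordinate direction there is a set
$J$ of consecutive layers such that

(a) $J$ differs by at most $\vep L$ layers from the set of layers
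meeting $LW$;

(b) the first and the last layer of $J$ satisfy $a(H)>a_0$;

(c) all but at most $K$ of the layers outside $J$ satisfy
$|a(H)|\le\vep$.
\end{thm}

The point is that $K$ does not depend on $L$. Take $\vep=a_0/2$ and
look at the $K+1$ layers beyond either end of $J$. This gives the
facets.

\begin{cor}
\label{facet}
There is $c>0$ such that, with the same probability, at each of the
$2d$ faces of the droplet there are adjacent layers $H$ (inner) and
$H'$ (outer) with $|\eta\cap H|-|\eta\cap H'|\ge cL^{d-1}$. That is, in
the plane between them, the contour plaquettes with the $-$ spin on the
inner side outnumber those with the $-$ spin on the outer side by at
least $cL^{d-1}$.
\end{cor}

Two questions are left open. We do not show that the microscopic facet
fills the whole facet of $W_v$. We also do not reach the roughening
temperature, which for $d=3$ is estimated numerically to lie about 8\%
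above our range \cite{hp}. The assumption $\be>\be_c(d-1)$ is needed
only through Lemma \ref{holes}; the other ingredients hold for all
$\be>\be_c(d)$.

The proof compares two costs. Suppose that the droplet has a cap of
volume $u\gg L^D$ made of layers of area at most $a_0L^D$. Giving this
volume back to the rest of the droplet costs $Cu/L$ (Lemma
\ref{growth}). At that price the cap can be moved onto an independent
flat interface (Lemma \ref{transfer}). There each layer has to pay for
its own perimeter, and the total is at least $c\,a_0^{-1/D}u/L$ (Lemmas
\ref{product}--\ref{mound}). For small $a_0$ the second cost is the
larger one.

This balance is the one used in \cite{bss} for the solid-on-solid
model, where there are no overhangs and no bulk phases, and a layer can
be erased by a Peierls argument. Ioffe and Shlosman \cite{is} treated a
solid-on-solid surface coupled to Bernoulli fields, also at very low
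temperature. For the Ising model the existence of microscopic facets is
stated as an open problem in \cite{bss,is,fs}. The rigidity of an
interface imposed by the boundary condition is due to Dobrushin
\cite{dob}, and van Beijeren \cite{vb} extended it to $\be>\be_c(d-1)$
by folding the system along a layer. Bricmont, El Mellouki and
Fr\"ohlich \cite{bef} showed that $k$ straight steps cost at least $k$
times the step free energy; Lemma \ref{product} is an inequality of
this kind for terraces of arbitrary shape. The exchange of clusters
between two copies comes from \cite{cmr,she}. We also borrow the
pattern argument of \cite{kes} in Lemma \ref{growth}, and the counting
of greedy lattice animals of \cite{cggk} in Lemma \ref{mound}.

\section{Graphical construction}

Distances are taken in the maximum norm, and the last coordinate is
called height. Give each edge an independent coin that succeeds with
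probability $1-\e^{-\be}$. Call the edge \emph{open} if its coin
succeeds and its two spins agree. The set $\omega$ of open edges is the
FK configuration \cite{gri}. Given $\omega$, the clusters that do not
touch the boundary have independent uniform signs. An edge is closed
with conditional probability at least $\e^{-\be}$, and the FK measure
increases stochastically when edges or wirings are added.

The \emph{Dobrushin measure} $\hnu$ is the Gibbs measure in the
cylinder $[-L,2L]^D\times\Z$ whose wall carries $-$ spins at heights
$\le0$ and $+$ spins at heights $\ge1$. It is unique, and is the limit
of the measures in finite cylinders, through which the statements below
are understood. Its FK marginal is the wired measure conditioned on
there being no open path between the two halves of the wall. This event
has probability at least $\e^{-CL^D}$, since it suffices to close the
edges between heights 0 and 1.

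\noindent{\bf Exchange of clusters. }
Let $\eta_1,\eta_2$ be independent Ising configurations whose domains
share a box $Q$ and its neighbors. Color $\eta_1\setminus\eta_2$
\emph{red} and $\eta_2\setminus\eta_1$ \emph{blue}, and \emph{link}
neighbors of the same color independently with probability
$1-\e^{-2\be}$. The connected components of colored sites of $Q$ are
called \emph{pieces}. A piece is \emph{free} if no link joins it to the
outside of $Q$.

Summed over the two copies, an edge between a colored and an uncolored
site contributes one plaquette, whatever the color. An edge between two
colored sites contributes none if the colors agree and two otherwise.
So the colors form an Ising model at inverse temperature $2\be$, and
the links are its FK configuration. Hence \emph{given all the rest, the
colors of the free pieces are independent and uniform}. Applying this
in large boxes with equal boundary conditions, we also see that under
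$\nu^+\otimes\nu^+$ and $\nu^-\otimes\nu^-$,
\begin{equation}
 \label{twopoint}
 \P(x\hbox{ and }y\hbox{ are joined by links})\le
 {\rm Cov}_{\nu^+}(\sigma_x,\sigma_y)\le\e^{-c|x-y|},
\end{equation}
where $\sigma_x$ is the spin at $x$. The last inequality is Theorem 1.1
of \cite{dgr}.

\noindent{\bf Blocks. }
Divide $\Z/L\Z$ into intervals of length $r$ or $r+1$. Their products,
extended periodically to $\Z^d$, are called \emph{blocks}. Fix
$0<\th<m^*/8$. A block $b$ is \emph{good} if

(i) the restriction of $\omega$ to the $5r$-neighborhood of $b$ has
exactly one cluster of diameter at least $r$, and this cluster meets
$b$; its sign $s$ is the \emph{label} of $b$;

(ii) in each layer of $b$ the density of $\eta$ is within $\th$ of
$\rho_s$.

\noindent Otherwise $b$ is \emph{bad} and has no label. Adjacent good
blocks have the same label. For two copies, $b$ is \emph{jointly good}
if it is good in both and

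(iii) either its labels are $(-,+)$, or no path of red links goes from
a site of $b$ to a site at distance $r$ from it.

\begin{lem}
\label{blocks}
Let $\be>\be_c(d)$. There is $\de=\de(\th,r)$, tending to 0 as
$r\to\infty$, such that for FK measures with arbitrary boundary
conditions, and any set $X$ of blocks at distance at least $30r$ from
the boundary,
\begin{equation}
 \label{peierls}
 \P(\hbox{all blocks of $X$ are bad})\le\de^{|X|}.
\end{equation}
The same holds for two independent copies and jointly bad blocks.
\end{lem}

\begin{pf}
Attach a fair sign to each site, and give each cluster not touching the
boundary the sign of its first site. When (i) holds, the spins within
distance $r+1$ of $b$ are determined by the label and by the variables
in the $5r$-neighborhood. So badness implies a local event: (i) fails,
or (ii) or (iii) fails for some choice of the labels.

In infinite volume this event has probability $o(1)$ as $r\to\infty$.
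For (i) this is Pisztora's theorem \cite{pis}, valid for all
$\be>\be_c(d)$ by \cite{slab}. With probability $1-o(1)$ the large
cluster is part of the infinite one, so choosing the label amounts to
choosing $\nu^+$ or $\nu^-$. Then (ii) follows from \reff{twopoint} and
Chebyshev's inequality, because there are $O(r)$ layers and each density
has variance $O(r^{-D})$. For equal labels (iii) follows from
\reff{twopoint}. For the labels $(+,-)$ the red set is stochastically
smaller than for $(+,+)$.

By Proposition 1.5 of \cite{dgr}, in a box of radius $N$ the wired and
free probabilities that an edge of the concentric box of radius $N/4$
is open differ by at most $\exp(-c(\log N)^{1+c})$. By monotone
coupling, the local event has probability $o(1)$ uniformly in the edges
outside the $30r$-neighborhood of $b$. Finally, a fixed fraction of the
blocks of $X$ have disjoint $30r$-neighborhoods.
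\end{pf}

If goodness means (i) alone, \reff{peierls} also holds for the
supercritical FK model on $\Z^D$, by \cite{pis,slab} for $D\ge3$ and by
\cite{cm} for $D=2$.

\noindent{\bf Animals. }
We regard the blocks as the sites of a new lattice. An \emph{animal} is
a finite set of blocks that is connected when diagonal neighbors are
allowed, and components are meant in this sense unless stated
otherwise. We use two standard facts \cite{dp,tim}.

First, the blocks of an animal $X$ having a nearest neighbor in the
infinite nearest-neighbor component of its complement form an animal
$Y$, the \emph{shell} of $X$. Every axis-parallel half-line starting in
$X$ meets $Y$. Hence each coordinate projection of $X$ has at most
$|Y|$ elements, and $|X|\le|Y|^{d/(d-1)}$ by the Loomis--Whitney
inequality. There are at most $C^m$ possible shells of size $m$ for
animals containing a given block. Second, if a cube is split into two
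nearest-neighbor connected parts, the blocks of one part having a
nearest neighbor in the other form an animal.

For any random family ${\mathcal Y}$ of disjoint animals of bad blocks
and any function $g\ge0$, expanding the product of the factors
$1+(\e^{g(Y)}-1)$ and using \reff{peierls} gives
\begin{equation}
 \label{moment}
 \E\exp\Bigl(\sum_{Y\in{\mathcal Y}}g(Y)\Bigr)\le
 \exp\Bigl(\sum_Y(\e^{g(Y)}-1)\,\de^{|Y|}\Bigr).
\end{equation}
In infinite volume, call a block \emph{enclosed} if it belongs to no
infinite nearest-neighbor path of good blocks. For small $\de$ the
components of the set of enclosed blocks are finite, and their shells
are disjoint and consist of bad blocks. Every block that is not
enclosed meets the infinite FK cluster.

A set $A$ of blocks is \emph{admissible} if each of its components has
at least $L^{1/3}$ blocks. We write $\vol A$ for its number of sites. A
block is \emph{heavy} if more than half of its sites are in $\eta$; a
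good block is heavy exactly when its label is $-$. Let $h_j(A)$ be the
number of sites at height $j$ in the heavy blocks of $A$, and
$h(A)=\sum_jh_j(A)$. These are increasing functions of $\eta$.

\section{Proof of the theorem}

Throughout, $r$ is large in terms of $\th$, and $L$ is large in terms
of everything else. The constants $c,C$ may depend on $d,\be,v$ and on
the margin $\la$ introduced below, but not on $a_0,\vep,\th$ or $r$.
The constants $C'$ may depend on all the fixed parameters, but not on
$L$. An event is \emph{negligible} if its probability is at most
$L^{C'}\exp(-2L^{D-1})$. A union of polynomially many negligible events
is negligible.

\begin{lem}
\label{growth}
Let $F(m)=\log\mu(|\eta|=m)$. For all $m\le L^d/2$,
\begin{equation}
 \label{lip}
 F(m)\le F(n)+C\,{(n-m)_+\over L}+CL^{D-1}.
\end{equation}
Moreover $F(n)\ge-(f(v)+o(1))L^D$.
\end{lem}

\begin{pf}
Put $C_1=2f(v)/(m^*v)$ and $G(m)=F(m)-C_1(n-m)_+/L$. Let $m$ be a
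maximizer of $G$ on $[0,L^d/2]$ and $G^*$ the maximum. By \reff{w1},
$G^*\ge-(f(v)+o(1))L^D$. Both assertions therefore follow from
$F(n)\ge G^*-CL^{D-1}$, which we now prove.

The function $f$ is strictly increasing, and
$f(v)-f(v')\le(v-v')f(v)/v$ for $0\le v'\le v$. So \reff{w1} also gives
$m=n+o(L^d)$. Since $F(m)\ge G^*$, \reff{w2} shows that under $\mu_m$
the configuration is close to a translate of $W_v$ with probability at
least $1/2$.

Split the torus into two halves of $L/2$ consecutive layers, and let
$u$ be the difference between their numbers of $-$ spins. The
cross-section of $W_v$ decreases away from its center and $\ell_v<1$.
Hence $u\ge cL^d$ when the first half is centered at the droplet.
Moving the halves by one layer changes $u$ by at most $2L^D$, and
moving them by $L/2$ layers changes its sign. So, if $|m-n|>2L^D$, some
position has $|m-n|-2L^D\le u\le|m-n|$. We can fix a position and such
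a value $u$ having $\mu_m$-probability at least $L^{-C}$.

The measure $\mu$ is reflection positive with respect to the planes
between the halves \cite{fils}. By the Cauchy--Schwarz inequality, the
probability that the halves contain $i$ and $j$ minus spins is at most
$\exp((F(2i)+F(2j))/2)$. Thus
\[
 F(m+u)+F(m-u)\ge2F(m)-C\log L .
\]
As $F-G$ is linear on $[m-u,m+u]$, both $G(m+u)$ and $G(m-u)$ are at
least $G^*-C\log L$. In all cases we have found $m'$ with
$|m'-n|\le2L^D$ and $F(m')\ge G^*-C\log L$.

Consider the even sites all of whose neighbors are $+$. Given the other
spins, the number $k$ of $-$ spins among them has a binomial law $b$.
Except with $\mu$-probability $\e^{-cL^d}$, these sites contain at
least $cL^d$ spins of each sign. In that case
$b(k+u)\,b(k-u)\ge b(k)^2\,\e^{-Cu^2/L^d}$ for $u=n-m'$. Summing over
the other spins and using the Cauchy--Schwarz inequality,
\[
 F(n)+F(2m'-n)\ge2F(m')-CL^{D-1}.
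\]
Since $F(2m'-n)\le G^*+CL^{D-1}$, we obtain $F(n)\ge G^*-CL^{D-1}$.
\end{pf}

In particular $\mu_n\le\e^{CL^D}\mu$. So \reff{peierls} and
\reff{moment} hold for $\mu_n$, for $\mu_n\otimes\nu^+$ and for
$\mu_n\otimes\hnu$, with an extra factor $\e^{CL^D}$.

\begin{lem}
\label{profile}
Outside a $\mu_n$-negligible event, all but $C'$ layers $H$ have the
following property: the fraction of $H$ covered by heavy blocks differs
from $a(H)$ by at most $C\th$.
\end{lem}

\begin{pf}
By (ii) the property holds if at most a fraction $\th$ of the blocks
meeting $H$ are bad. Let $q\ge(L/2r)^D$ be the number of blocks in a
layer of blocks. The probability that $k$ layers of blocks fail is at
most $\e^{CL^D}L^k(2\de^\th)^{kq}$. Take $2\de^\th<1/2$ and then $k$
large.
\end{pf}

The next three lemmas concern the Dobrushin measure. For $j\ge1$ let
$\K_j$ be the set of sites at height $j$ joined to the wall by an open
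path that stays at height $j$. It includes the wall sites and we regard
it as a subset of $\Z^D$. All its spins are $+$. Let $\phi$ be the
wired FK measure on $[-L,2L]^D$ and $\K$ its boundary cluster.

\begin{lem}
\label{product}
For nonnegative decreasing set functions $g_1,\dots,g_k$,
\[
 \hnu\Bigl[\prod_{j=1}^kg_j(\K_j)\Bigr]\le\prod_{j=1}^k\phi[g_j(\K)].
\]
\end{lem}

\begin{pf}
Fold the cylinder along height 1, identifying each site with its mirror
image. Call a site \emph{symmetric} if it has the same spin as its
image. All sites at height 1 are symmetric, and they are the only
symmetric sites of the wall. As in the exchange of clusters, the
interaction between symmetric and nonsymmetric sites does not depend on
the spins. Given the set of symmetric sites, their spins form an Ising
model with inverse temperature $\be$ on the edges at height 1 and
$2\be$ on the folded edges. Take its FK configuration, using the
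original coins at height 1 and new ones elsewhere.

Now flip the cluster of the wall, including its wall sites and both
mirror copies of its other sites. This is a weight preserving
bijection. It maps $\hnu$ to the measure $\hnu'$ whose wall is $-$ at
heights $\le1$, which is $\hnu$ translated up by one unit. It only adds
sites to $\eta$, and it maps $\K_1$ to the set $\K'$ of sites joined to
the wall by open paths of $-$ spins at height 1.

Let $g(\eta)$ be the average of $\prod_{j\ge2}g_j(\K_j)$ over the
coins. It is increasing in $\eta$, whereas the average of $g_1(\K')$
over the coins is decreasing in $\eta$. By the flip and the FKG
inequality,
\[
 \hnu[g_1(\K_1)\,g]\le\hnu'[g_1(\K')\,g]\le\hnu'[g_1(\K')]\;\hnu'[g].
\]
The folded graph always contains the whole layer at height 1. So $\K'$
stochastically dominates $\K$, and $\hnu'[g_1(\K')]\le\phi[g_1(\K)]$.
Finally $\hnu'[g]=\hnu[\prod_{j\ge2}g_j(\K_{j-1})]$, and we conclude by
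induction.
\end{pf}

\begin{lem}
\label{holes}
Given radii $R_j\ge C$, let $S_j$ be the number of sites of the
cylinder at height $j$ whose distance to $\K_j$ exceeds $R_j$. For
$0<\vep\le4^D$ and $t>0$, with $\hnu$-probability at least $1-\e^{-t}$,
\[
 \sum_{j=1}^L\min\{S_j,\vep L^D\}\le
 C\vep^{1/D}Lt+CL^D\sum_{j=1}^L\e^{-cR_j}.
\]
\end{lem}

\begin{pf}
Under $\phi$, the set $\K$ dominates the trace of the infinite cluster
of the FK model on $\Z^D$, which is supercritical because
$\be>\be_c(D)$. Use $D$-dimensional blocks of a fixed large side. Let
$x$ be at distance more than $R$ from the infinite cluster. All blocks
within distance $R/2$ of $x$ are enclosed. So $x$ lies in a component
of enclosed blocks whose shell has $m\ge cR$ blocks, and this component
has at most $Cm^{D/(D-1)}$ sites.

Put $s=c_0\vep^{-1/D}/L$ and $g(m)=s\min\{Cm^{D/(D-1)},\vep L^D\}$.
Bounding the minimum by the geometric mean with weights $(D-1)/D$ and
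$1/D$, we get $g(m)\le m$ if $c_0$ is small. Hence
$\e^{g(m)}-1\le Csm^2\e^m$. If $S$ counts the sites at distance more
than $R$ from $\K$, then \reff{moment} gives
\[
 \log\phi\bigl[\e^{s\min\{S,\vep L^D\}}\bigr]
 \le CsL^D\sum_{m\ge cR}m^2(C\de)^m\le CsL^D\e^{-cR}.
\]
Since $S$ is decreasing in $\K$, Lemma \ref{product} and Markov's
inequality finish the proof.
\end{pf}

Lemma \ref{holes} controls the thick parts of a hill standing on the
interface. The thin parts are controlled by the bad blocks around them.

\begin{lem}
\label{mound}
Let $0<\vep\le1$ and $t\ge L^{D-1}$. With $\hnu$-probability at least
$1-3\e^{-t}$, every admissible set $A$ of blocks in
$[0,L]^D\times[1,L]$ satisfies
\begin{equation}
 \label{eqmound}
 \sum_j\min\{h_j(A),\vep L^D\}\le
 \th\,\vol A+C(\vep^{1/D}+\th)Lt+C'L^D.
\end{equation}
\end{lem}

\begin{pf}
Let $M=\lfloor L^{1/(8d)}\rfloor$ and $z_m=zm^{d+2}$, where the integer
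$z\ge100r$ is chosen below. Then $z_M\le\sqrt L$ and $M^{d+1}\le
L^{1/6}$. Let $\Omega$ be the box of blocks with heights in $[1,L]$ at
distance at least $40rM$ from the wall. If the lowest height of
$b\in\Omega$ is at least $2z_1$, let $m(b)$ be the largest $m\le M$ for
which it is at least $2z_m$. Call $b$ \emph{exposed at scale} $m\le
m(b)$ if an animal of $m$ bad blocks comes within block distance $m$ of
$b$. The blocks whose lowest height is less than $2z_1$ are also called
exposed, and for them we set $m(b)=1$. We apply Lemma \ref{holes} with
$R_j=r\,m(b)$, where $b$ meets height $j$ (and $R_j=r$ if no block of
$\Omega$ does). Then $\sum_j\e^{-cR_j}\le C'$.

\emph{Step 1. If $b\in\Omega$ has label $-$ and is not exposed, its
sites at height $j$ are counted in $S_j$.} Put $m=m(b)$. Otherwise
$\K_j$ meets a block within distance $m$ of $b$. Following $\K_j$ to
the wall, we get a nearest-neighbor path of blocks, none with label
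$-$, from there to the boundary of the cube of radius $3m$ around $b$.

Inside this cube, let $X$ be the nearest-neighbor component of $b$
among the blocks with label $-$. Let $X'$ be the nearest-neighbor
component of the complement of $X$ containing the path. The blocks of
$X'$ next to $X$ form an animal $Y$ of bad blocks, which comes within
distance $m$ of $b$. If $|Y|\ge m$, a part of $Y$ exposes $b$ at scale
$m$. If $|Y|<m$, then $Y$ avoids the boundary of the cube and separates
$b$ from it. So $Y$ meets both vertical half-lines from $b$, and
exposes $b$ at scale $|Y|$. Both cases are excluded.

\emph{Step 2. Few blocks of an admissible set are exposed.} Let
${\mathcal C}$ be the FK cluster of the lower half of the wall, and $U$
its number of sites with heights in $[1,\sqrt L]$. Let $x_j$ be the
number of sites at height $j$ joined to the lower half of the wall by
open paths of height at most $j$. For each $m\le M$ some $j\in[1,z_m]$
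has $x_j\le U/z_m$.

Condition on the edges up to height $j$. To keep the two halves of the
wall disconnected, it suffices to close the $x_j$ edges going up from
those sites. Hence, for blocks above height $j+30r$, \reff{peierls}
holds conditionally with the extra factor $\e^{\be x_j}$.

Fix $m$, $j\le z_m$ and $k$, and let
\[
 N=\lceil k\de^{m/(4d)}+kL^{-1/4}+\be x_j+2t\rceil .
\]
Suppose that some admissible $A\subset\Omega$ with $k$ blocks has
blocks exposed at scale $m$ by $N$ disjoint animals. These animals lie
above height $z_m+30r$. Assign to each one a block of $A$ that it
exposes. Visit the components of $A$ by paths of total length at most
$2k$, and list the assigned blocks in the order of the visit.

There are at most $2^N$ ways to say which entries start a component,
and at most $(CL^d)^{kL^{-1/3}}\le\exp(kL^{-1/4})$ ways to place those
entries. The other entries are given by increments of total length at
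most $2k$, for which there are at most $(C(1+k/N))^{dN}\le
(C\de^{-m/4})^N$ choices. Given the list, there are at most $C^{mN}$
choices for the animals. So the conditional probability of our
supposition is at most
\[
 \exp(kL^{-1/4}+\be x_j)\,(C\de^{3/4})^{mN}\le\e^{-2t}.
\]
With probability at least $1-\e^{-t}$ it fails for all $m,j,k$.

In that case, by taking a maximal disjoint family of exposing animals,
we see that at most $Cm^dN$ blocks of $A$ are exposed at scale $m$.
Choose $j$ with $x_j\le U/z_m$ and sum over $m\le M$. For $\de$ small,
and then $z$ large in terms of $r$ and $\th$, the exposed blocks of any
admissible $A\subset\Omega$ have volume at most
\begin{equation}
 \label{exposed}
 \th\,(\vol A+U+Lt)+C'L^D.
\end{equation}

\emph{Step 3. Conclusion.} Consider the box formed by the blocks of
$\Omega$ that meet the heights $[1,\sqrt L]$. Let $A_1$ consist of its
outermost blocks and of its blocks meeting ${\mathcal C}$. This set is
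admissible and $U\le\vol A_1+C'L^D$. An unexposed block is good, and it
has label $-$ if it meets ${\mathcal C}$. By Step 1 and \reff{exposed},
\[
 \vol A_1\le\sum_jS_j+\th\,(\vol A_1+U+Lt)+C'L^D .
\]
As $\th<1/8$, Lemma \ref{holes} with $\vep=4^D$ gives $U\le
CLt+C'L^D$.

For a general $A$, the unexposed heavy blocks have label $-$. So the
left side of \reff{eqmound} is at most $\sum_j\min\{S_j,\vep L^D\}$
plus \reff{exposed}. A second application of Lemma \ref{holes} proves
the lemma.
\end{pf}

We now move a part of the droplet to another system. Fix $\la>0$. Let
$Q_0$ be a box whose $\la L$-neighborhood $Q_1$ has sides at most
$3L/4$ and satisfies $n+|Q_1|\le L^d/2$. We regard $Q_1$ both as a
subset of $\T$ and of $\Z^d$, with coordinates chosen so that
$Q_1\subset[0,L]^D\times[-L+1,L]$. Let $(\eta_1,\eta_2)$ have law
$\mu_n\otimes\nu$, where $\nu$ is $\nu^+$ or $\hnu$. A block in $Q_1$
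is a \emph{defect} if it is jointly bad or has labels $(-,+)$. Let
$\Delta$ be the union of the components of defects having at least
$L^{1/3}$ blocks.

There are at most $C^k$ admissible sets of $k$ blocks in $Q_1$. So, by
\reff{peierls}, the following holds outside a negligible event:
\begin{equation}
 \label{quarter}
 \begin{array}{c}
 \hbox{in every admissible set in $Q_1$ with at least $CL^D$ blocks,}\\
 \hbox{at most a quarter of the blocks are jointly bad.}
 \end{array}
\end{equation}

\begin{lem}
\label{transfer}
For $u\ge C'L^D$ and every increasing event $B$ depending on the spins
in $Q_0$,
\[
 \mu_n\otimes\nu\,(\eta_1\in B,\ \vol\Delta\le u)\le
 \e^{Cu/L}\,\nu(B)+\e^{-2L^{D-1}}.
\]
\end{lem}

\begin{pf}
Consider the components $X$ of defects that have fewer than $L^{1/3}$
blocks and contain none of the outermost blocks of $Q_1$. Their shells
are jointly bad, because adjacent good blocks have the same labels.
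Apply \reff{moment} with $g(Y)=\min\{1,L^{-2/3}|Y|^{2d}\}$. Since
$d-2/3>D$, this shows that
\begin{equation}
 \label{squares}
 \sum_X|X|^2\le CL^d
\end{equation}
except with probability $\e^{-L^D}$.

If $\vol\Delta\le u$, then for some $s\in[\la L/3,2\la L/3]$ the
$s$-neighborhood $Q$ of $Q_0$ has at most $Cu/L$ boundary sites in
$\Delta$. At the cost of a factor $L$, fix $s$. Draw anew the links on
the edges leaving $Q$; the spins and links still have the same joint
law. With conditional probability at least $\e^{-Cu/L}$, no new link
leaves $Q$ from a site of $\Delta$. Let $E$ be the event that this
happens, that \reff{squares} holds, that $\eta_1\in B$ and that
$\vol\Delta\le u$. It remains to bound $L\e^{Cu/L}\mu_n\otimes\nu(E)$.

Call a piece of $Q$ \emph{small} if it has at most $\sqrt L$ sites. By
(iii), a red piece of diameter at least $2r$ meets only defects. So on
$E$ the red pieces that are not small lie in $\Delta$ and are free. The
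small pieces meeting $Q_0$ are also free, since they cannot reach the
boundary of $Q$. Let $\xi$ be the number of red sites minus the number
of blue sites in the small free pieces. Let $V$ be the sum of the
squares of the sizes of the small free red pieces. By \reff{squares},
on $E$ we have $V\le V_0:=C'L^d+u\sqrt L$.

Suppose first that $\xi\le u$. Reverse the color of every free piece.
This is an involution preserving $\mu\otimes\nu$. Afterwards $|\eta_1|$
lies in $[n-2u,L^d/2]$, and $\eta_2$ contains the former $\eta_1\cap
Q_0$, so that $\eta_2\in B$. By \reff{lip},
\[
 \mu_n\otimes\nu\,(E,\ \xi\le u)\le
 \nu(B)\sum_{n-2u\le m\le L^d/2}\e^{F(m)-F(n)}\le\e^{Cu/L}\,\nu(B).
\]

Suppose now that $\xi=x>u$. Under $\mu\otimes\nu$, condition on
everything except the colors of the small free pieces. This fixes
$n_0:=|\eta_1|-\xi/2$. Since $\e^{y-2y^2}+\e^{-y}\le2$ for $y\ge0$, the
conditional expectation of $\exp(p\xi-2p^2V)$ is at most 1 for every
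$p>0$. Also $\xi\ge0$ has conditional probability at least $1/2$. Hence
\begin{eqnarray*}
 \lefteqn{\mu\otimes\nu\,(|\eta_1|=n,\ \xi=x,\ V\le V_0)}\\
 &&\le\;\e^{-px+2p^2V_0}\;\mu\otimes\nu\,(n_0=n-x/2)\\
 &&\le\;2\,\e^{-px+2p^2V_0}\;\mu(n-x/2\le|\eta|\le L^d/2)\\
 &&\le\;\exp\bigl(F(n)-px+2p^2V_0+Cx/L\bigr),
\end{eqnarray*}
by \reff{lip} again. Take $p=C_2/L$ with $C_2$ large. If $u\ge C'L^D$
with $C'$ large, then $2p^2V_0\le u/L$. After dividing by $\e^{F(n)}$,
summing over $x>u$ and multiplying by $L\e^{Cu/L}$, the result is at
most $\e^{-3L^{D-1}}$.
\end{pf}

The first application of Lemma \ref{transfer} excludes thin plates away
from the droplet, which \reff{w2} does not detect.

\begin{lem}
\label{plates}
For every $a_0>0$ and every small $\la>0$ there is $\th>0$ such that,
outside a $\mu_n$-negligible event, the following holds for all layers
$H$. If the sum of $a(H')$ over the parallel layers $H'$ within
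distance $\la L$ of $H$ is at most $\th L$, then $a(H)\le a_0$.
\end{lem}

\begin{pf}
Divide $H$ into flat boxes $Q_0$ with sides between $\la L$ and $2\la
L$. If $a(H)>a_0$, then for one of them the event $B$ occurs that the
density of $\eta$ in $Q_0$ exceeds $\rho_++m^*a_0$.

To bound $\nu^+(B)$, use auxiliary blocks whose accuracy and side
depend only on $d$, $\be$ and $a_0$. Under $\nu^+$ the blocks that are
not enclosed have label $+$. So on $B$ at least $ca_0q$ of the $q$
blocks meeting $Q_0$ are enclosed. By projecting vertically, the shells
of their components have total size at least $ca_0q$. Then
\reff{moment} with $g(Y)=|Y|$ gives $\nu^+(B)\le\exp(C\de
q-ca_0q)\le\exp(-c_1L^D)$. Here $c_1>0$ depends on $a_0$ and $\la$ but
not on $\th$.

Now take blocks of accuracy $\th$. By the hypothesis and Lemma
\ref{profile}, the heavy blocks of $\eta_1$ in $Q_1$ have volume at
most $C\th L^d$. The jointly good blocks of $\Delta$ are heavy for
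$\eta_1$, so \reff{quarter} gives $\vol\Delta\le C\th L^d$. By Lemma
\ref{transfer} with $\nu=\nu^+$, the probability in question is at most
$\exp((C\th-c_1)L^D)$ plus negligible terms. Choose $\th$ small.
\end{pf}

\begin{lem}
\label{run}
There is $a_0\in(0,v)$ such that for every $\vep>0$ there is $K$ with
the following property. Outside a $\mu_n$-negligible event, every set
$I$ of at least $(1-\ell_v)L/2$ consecutive layers, all with $a(H)\le
a_0$, contains at most $K$ layers with $|a(H)|>\vep$.
\end{lem}

\begin{pf}
By a union bound we may fix $I$. Take $\la$ small, depending only on
$d,\be,v$. Divide $I$ into at most $C$ boxes $Q_0$ with horizontal
sides between $\la L$ and $2\la L$, each reaching from one end of $I$
to its middle. Their neighborhoods $Q_1$ satisfy the conditions stated
before Lemma \ref{transfer} and do not reach the other end of $I$.

Put $\ka=\min\{\vep/2,1/4\}$. Let $\Phi(\eta)$ be the maximum of $h(A)$
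over the admissible sets $A$ of blocks contained in $I$ with
$h(A)\ge\ka\,\vol A$. Fix $u\ge C'L^D$. Let $E$ be the event that
$\Phi=u$, that $a(H)\le a_0$ throughout $I$, and that the conclusion of
Lemma \ref{profile} holds. We show that $E$ is negligible, choosing
first $a_0$, then $\th$ small in terms of $a_0$ and $\ka$, then $r$,
and then $C'$.

On $E$, one of the boxes $Q_0$ contains heavy blocks of volume at least
$2cu$ from a maximizing set. Restrict this set to $Q_0$ and add the
outermost blocks of $Q_0$. By Lemma \ref{profile}, the resulting
admissible set $A_0$ satisfies
\[
 \vol A_0\le2u/\ka,\qquad\sum_j\min\{h_j(A_0),2a_0L^D\}\ge cu .
\]
Let $B$ be the increasing event that such a set exists in $Q_0$. Choose
coordinates so that the end of $I$ touched by $Q_0$ is at height 1 and
$I$ lies above it. Apply Lemma \ref{mound} with $\vep$ replaced by
$2a_0$, and with $t$ a small multiple of $a_0^{-1/D}u/L$. Then the
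right side of \reff{eqmound} is less than $cu$ for any set of volume at
most $2u/\ka$. Hence
\begin{equation}
 \label{gain}
 \hnu(B)\le3\exp(-c\,a_0^{-1/D}u/L).
\end{equation}

Next we bound $\vol\Delta$ for $\nu=\hnu$ and $\eta_1\in E$. Let
$\Delta^+$ consist of the blocks of $\Delta$ with heights $\ge1$,
together with the lowest layer of blocks of $Q_1$ with heights $\ge1$.
Define $\Delta^-$ symmetrically for heights $\le0$. Both sets are
admissible. By \reff{quarter}, each of them either has volume at most
$C'L^D$, or has at least a quarter of its volume in good blocks with
labels $(-,+)$.

For $\Delta^+$ these blocks are heavy for $\eta_1$ and lie in $I$, so
$\vol\Delta^+\le4u+C'L^D$ by the definition of $\Phi$. For $\Delta^-$
they are heavy for the complement of $\eta_2$. The measure $\hnu$ is
invariant under the spin flip combined with the reflection in height
$1/2$. So Lemma \ref{mound}, with $\vep$ replaced by 1 and
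$t=2L^{D-1}$, gives $\vol\Delta^-\le C'L^D$ outside a negligible event.
Therefore $\vol\Delta\le5u$.

By Lemma \ref{transfer} and \reff{gain}, up to negligible terms,
\[
 \mu_n(E)\le C\exp\bigl((C-c\,a_0^{-1/D})\,u/L\bigr).
\]
The constants $c,C$ depend only on $d,\be,v$. We fix $a_0<v$ so that
$c\,a_0^{-1/D}\ge C+2$. Then $E$ is negligible, and summing over $u$ we
may assume that $\Phi\le C'L^D$.

Finally, discard the exceptional layers of Lemma \ref{profile} and the
$r+1$ layers at each end of $I$. The remaining layers of $I$ have
$a(H)\ge-\vep$. If $k$ of them have $a(H)>\vep$, heavy blocks cover at
least a fraction $\vep/2$ of each. The blocks meeting these $k$ layers
then form a set allowed in the definition of $\Phi$. Hence $k\vep
L^D/2\le\Phi\le C'L^D$, which bounds $k$.
\end{pf}

\begin{pf*}{Proof of Theorem \ref{main}.}
Take $a_0$ from Lemma \ref{run}. Choose a small
$\la<\min\{\vep,1-\ell_v\}/10$, and then $\th\le\vep$ small, in
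particular no larger than the value given by Lemma \ref{plates}. By
\reff{w2} and the last assertion of Lemma \ref{growth}, outside a
negligible event $\eta$ is $\th$-close to a translate $W$ of $W_v$.

Fix a direction. By Lemma \ref{plates}, all layers at distance at least
$2\la L$ from $LW$ have $a(H)\le a_0$. Let $I$ be the maximal set of
consecutive layers with $a(H)\le a_0$ that contains them, and let $J$
be its complement. The set $J$ is not empty, since the average of
$a(H)$ over all layers is $v+o(1)>a_0$. So (b) holds by the maximality
of $I$, and (c) is Lemma \ref{run}.

It remains to prove (a). By construction $J$ lies within distance $2\la
L$ of $LW$. Suppose that it misses more than $\vep L/2$ of the layers
meeting $LW$. Then $I$ covers a slab containing a volume of $W$ at
least $v_1$, where $v_1>0$ depends only on $\vep$ and $W_v$. If
$\th<v_1/2$, this gives $\sum_{H\in I}a(H)\ge v_1L/2$, which
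contradicts Lemma \ref{run} applied with $v_1/4$ in place of $\vep$.

All the events excluded are negligible, so their total probability is
at most $\exp(-L^{d-2})$ for large $L$.
\end{pf*}

\end{document}
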